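\documentclass[10pt]{amsart}
\usepackage{latexsym,amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corr}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\WW}{{\mathbb W}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\tw}{\widetilde w}
\newcommand{\negl}{O(\la^{-\infty})}

\begin{document}

\title{Sharp localized $L^p$-estimates of eigenfunctions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Eigenfunctions, small-scale equidistribution, decoupling}
\subjclass[2020]{Primary 58J51; Secondary 35P20, 42B37}

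\begin{abstract}
Sogge bounded the critical $L^{p_c}$-norm of an eigenfunction, $p_c=\frac{2(n+1)}{n-1}$, in terms of its $L^2$-norms over geodesic balls of radius $r$. We improve his bound by a factor $r^{1/p_c}$, on every compact manifold, whenever $r\ge\la^{-\frac12+\delta}$ for some $\delta>0$. There is no loss in $\la$, and the resulting inequality is saturated on the sphere for each such radius and each possible size of the local $L^2$-norms. It gives bounds with the optimal power of these norms for all $2<p\le\infty$. The range of radii cannot be extended to $\delta=0$, where the inequality fails by at least a logarithm. For the remaining radii, down to the wavelength, we obtain the correct bound up to a factor $(\la r)^\e$. In particular, eigenfunctions which equidistribute at scale $\la^{-\frac12}$ have $L^{p_c}$-norms which are $O(\la^\e)$.
\end{abstract}

\maketitle

\section{Introduction}

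Let $(M,g)$ be a smooth closed Riemannian manifold of dimension $n\ge2$. We are concerned with solutions of
\begin{equation}\label{1.1}
-\Delta_ge_\la=\la^2e_\la,\qquad \|e_\la\|_{L^2(M)}=1,\qquad\la\ge1 .
\end{equation}
We measure their concentration on geodesic balls by
$$
\cN_r(e_\la)=r^{-\frac12}\sup_{x\in M}\|e_\la\|_{L^2(B_r(x))},\qquad \la^{-1}\le r\le \operatorname{Inj}M .
$$
A covering argument and \cite[(4.1)]{Sloc} show that
\begin{equation}\label{1.2}
c\,r^{\frac{n-1}2}\le\cN_r(e_\la)\le C .
\end{equation}
Our main result determines how much a gain over the upper bound here is worth at the critical exponent $p_c=\frac{2(n+1)}{n-1}$.

\begin{theorem}\label{main}
For every $\delta>0$ there is a constant $C$, depending only on $\delta$ and $(M,g)$, such that all solutions of \eqref{1.1} satisfy
\begin{equation}\label{1.3}
\|e_\la\|_{L^{p_c}(M)}\le C\la^{\frac1{p_c}}\,\cN_r(e_\la)^{\frac2{n+1}},\qquad \la^{-\frac12+\delta}\le r\le\operatorname{Inj}M .
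\end{equation}
\end{theorem}

For $r\approx1$ this is the case $p=p_c$ of Sogge's universal bounds \cite{Seig},
\begin{equation}\label{1.4}
\|e_\la\|_{L^p(M)}\le C\la^{\sigma(p)},\qquad
\sigma(p)=\max\bigl\{\tfrac{n-1}2(\tfrac12-\tfrac1p),\ n(\tfrac12-\tfrac1p)-\tfrac12\bigr\}.
\end{equation}
For small $r$ it should be compared with the main theorem of \cite{Sloc}, which grew out of work of Hezari and Rivi\`ere \cite{HR}. In our notation that theorem reads
\begin{equation}\label{1.5}
\|e_\la\|_{L^{p_c}(M)}\le C(\la/r)^{\frac1{p_c}}\,\cN_r(e_\la)^{\frac2{n+1}},\qquad\la^{-1}\le r\le\operatorname{Inj}M .
\end{equation}
It beats \eqref{1.4} only when $\cN_r\ll r^{\frac{n-1}4}$, whereas \eqref{1.3} does so as soon as $\cN_r\ll1$. It was suggested in \cite[\S3]{Sloc} that \eqref{1.5} is probably sharp for all $r$. Theorem~\ref{main} shows that it is not. In \S4 we shall see that, for the same radii, \eqref{1.3} yields
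\begin{equation}\label{1.6}
\|e_\la\|_{L^p(M)}\le C\la^{\sigma(p)}\,\cN_r(e_\la)^{1-\frac2p},\qquad 2<p\le\infty .
\end{equation}

One can also improve \eqref{1.5} at the smaller radii.

\begin{theorem}\label{small}
For every $\e>0$,
\begin{equation}\label{1.7}
\|e_\la\|_{L^{p_c}(M)}\le C_\e(\la r)^\e\,(\la+r^{-2})^{\frac1{p_c}}\,\cN_r(e_\la)^{\frac2{n+1}},\qquad\la^{-1}\le r\le\operatorname{Inj}M .
\end{equation}
\end{theorem}

Together, the two theorems contain \eqref{1.5}, and they are stronger whenever $\la^{-1}\ll r\ll1$. For $r\le\la^{-\frac12}$ the highest weight spherical harmonics have $\cN_r\approx(\la r^2)^{\frac{n-1}4}$, so they saturate \eqref{1.7} apart from the factor $(\la r)^\e$. The next result says that neither the bound \eqref{1.3} nor the condition $\delta>0$ can be improved.

\begin{theorem}\label{sharp}
Let $M=S^n$ and $\la=\sqrt{k(k+n-1)}$, with $k$ large.
\begin{enumerate}
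\item[(i)] If $\la^{-\frac12}\le r\le1$ and $r^{\frac{n-1}2}\le\mu\le1$, then some solution of \eqref{1.1} has $\cN_r(e_\la)\le C\mu$ and $\|e_\la\|_{L^p}\ge c\la^{\sigma(p)}\mu^{1-\frac2p}$ for all $p\ge p_c$.
\item[(ii)] Some solution of \eqref{1.1} has
$\|e_\la\|_{L^{p_c}}\ge c\,(\la\log\la)^{\frac1{p_c}}\,\cN_{\la^{-1/2}}(e_\la)^{\frac2{n+1}}$.
\end{enumerate}
The positive constants $c$ and $C$ depend only on $n$.
\end{theorem}

Our bounds have the following consequence for eigenfunctions which are evenly spread at a small scale.

\begin{corr}\label{cor}
Suppose that $\int_{B_r(x)}|e_\la|^2\,dV_g\le C_0r^n$ for all $x\in M$. If $r\ge\la^{-\frac12+\delta}$, then
$$
\|e_\la\|_{L^{p_c}(M)}\le C(r^2\la)^{\frac1{p_c}} .
$$
If $r=\la^{-\frac12}$, then $\|e_\la\|_{L^{p_c}(M)}\le C_\e\la^\e$ for every $\e>0$.
\end{corr}

Indeed, the hypothesis says that $\cN_r\le Cr^{\frac{n-1}2}$, and we insert this in \eqref{1.3} and \eqref{1.7}. The corresponding bound in \cite[(4.8)]{Sloc} is $(r\la)^{1/p_c}$. Thus the gain is squared, and the bound $\la^\e$ requires equidistribution only at the square root of the wavelength. The corollary applies at the logarithmic scales of Han \cite{H} and Hezari and Rivi\`ere \cite{HR}, where a loss of $\la^\e$ would be fatal. In their setting of negative curvature, however, Huang and Sogge \cite{HS} have since obtained a larger gain by using the global geometry.

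Most of the work since \cite{Sloc} on controlling $L^p$-norms by local $L^2$-norms has dealt with $\la^{-\frac12}$-tubes about geodesics; see Sogge \cite{SII}, Blair and Sogge \cite{BS}, Gao, Wu and Xi \cite{GWX}, Liu and Xi \cite{LX}, and Qian \cite{Q}. At $p=p_c$ no positive power of the tube norm can simply be inserted on the right of \eqref{1.4}; see \cite[Theorem~1.2]{Q}. For balls, \eqref{1.5} is the best previous bound that we know of.

As in \cite{GWX} and \cite{LX}, a basic tool for us is the refined decoupling inequality of Guth, Iosevich, Ou and Wang \cite{GIOW}, which was extended to variable coefficients by Iosevich, Liu and Xi \cite{ILX}. We derive the variant that we need from the theorem of Bourgain and Demeter \cite{BD}, following these papers and Beltran, Hickman and Sogge \cite{BHS}. Theorem~\ref{small} is a fairly direct consequence. The new point is the removal of the factor $\la^\e$ at the critical exponent. This is possible because the balls are wider than the wave packets by a power of $\la$. We use this to arrange that each appeal to decoupling comes with a power gain, while the terms without a gain are covered by Stein's oscillatory integral theorem. The argument also borrows Bourgain's bushes \cite{Bbush} and Wolff's induction on scales \cite{W}.

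\section{Oscillatory integrals and wave packets}

In this section and the next we write $d=n-1$ and $p=p_c=2+\frac4d$. We may assume that $\la$ is large and, by \eqref{1.2} and \eqref{1.4}, that $r\le1$. Quantities which are $\negl$ will be called negligible.

Fix $(x_0,\xi_0)\in S^*M$. Take Fermi coordinates $x=(y,t)\in\R^d\times\R$ about a hypersurface with conormal $\xi_0$ at $x_0$, so that $x_0=0$, $\xi_0=dt$, $g=dt^2+g_t(y)$ and $g_0(0)$ is Euclidean. Let $\phi(x,\xi)$, $\xi\in\R^d$, solve
$$
\partial_t\phi=(1-|\partial_y\phi|_{g_t}^2)^{\frac12},\qquad\phi(y,0,\xi)=y\cdot\xi,
$$
near the origin, and put $\Gamma=\partial_\xi\phi$. At the origin $\partial_y\Gamma=I$, $\partial_t\Gamma=0$, $\partial_y\partial_\xi\Gamma=0$ and $\partial_t\partial_\xi\Gamma=-I$. We work on small cubes $X\subset\R^n$ and $\Omega\subset\R^d$, centered at $0$, on which these identities nearly hold. Then each map $x\mapsto(\Gamma(x,\xi),t)$ is $C^1$-close to the identity, and
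\begin{equation}\label{2.1}
\bigl|\Gamma(x,\xi)-\Gamma(x',\xi)-\Gamma(x,\xi')+\Gamma(x',\xi')+(t-t')(\xi-\xi')\bigr|\le\tfrac1{10}|x-x'|\,|\xi-\xi'| .
\end{equation}
As $|x-x'|\le2|t-t'|+2|\Gamma(x,\xi)-\Gamma(x',\xi)|$, it follows that
\begin{equation}\label{2.2}
|x-x'|\,|\xi-\xi'|\lesssim|\Gamma(x,\xi)-\Gamma(x',\xi)|+|\Gamma(x,\xi')-\Gamma(x',\xi')| .
\end{equation}

All functions $f$ below are supported in $\frac34\Omega$. Given an amplitude $a$ which is bounded in $C^\infty$ uniformly in $\la$, set
$$
Ef(x)=\la^{\frac d2}\int e^{i\la\phi(x,\xi)}a(x,\xi)f(\xi)\,d\xi .
$$
The phase satisfies the Carleson--Sj\"olin condition, so Stein's theorem \cite[Theorem~2.2.1]{SBook} gives
\begin{equation}\label{2.3}
\int_X|Ef|^p\lesssim\la\|f\|_2^p .
\end{equation}
Let $\Pi_r$ be the Fourier projection onto frequencies of size at most $\la r$, and put
$$
\cM_rf(x)=\bigl\|\Pi_r\bigl(e^{i\la\phi(x,\cdot)}f\bigr)\bigr\|_2^2 .
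$$
This is the mass of the part of $Ef$ which passes within distance $r$ of $x$. The following lemma is of a standard type; a close relative is \cite[Lemma~2.1]{Q}.

\begin{lemma}\label{rep}
There are a cube $Q_0$ centered at $0$ with $8Q_0\subset X$, an amplitude $a$, and a compactly microlocalized semiclassical pseudodifferential operator $A$, with parameter $h=\la^{-1}$ and elliptic at $(x_0,\xi_0)$, with the following property. For each $e_\la$ there is an $f$ supported in $\frac12\Omega$ such that $Ae_\la=Ef+\negl\|e_\la\|_{L^2(X)}$ on $Q_0$ and
\begin{equation}\label{2.4}
\|f\|_2\lesssim\|e_\la\|_{L^2(X)},\qquad\sup_{4Q_0}\cM_rf\lesssim\cN_r(e_\la)^2\quad\text{for }r\ge\la^{-\frac12}.
\end{equation}
\end{lemma}

\begin{proof}
We use the semiclassical calculus of \cite{Z}. Errors are measured relative to $\|e_\la\|_{L^2(X)}$, and $(\eta,\tau)$ is dual to $(y,t)$. Solving for the symbols term by term, we factor
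$$
-h^2\Delta_g-1=(hD_t+\Lambda')(hD_t-\Lambda)+\mathcal R .
$$
Here $\Lambda,\Lambda',\mathcal R$ act in $y$ and depend on $t$. Near $(x,\eta)=0$ the first two have principal symbol $(1-|\eta|^2_{g_t})^{1/2}$, and the third has symbol $O(h^\infty)$. Extend $\Lambda$ so that it has a compactly supported symbol with real principal part, and let $U(t)$ be the propagator of $hD_t-\Lambda$, with $U(0)=I$.

Let $\chi\in C_0^\infty(\R^d)$ equal $1$ near $0$ and have very small support. Put
$$
\chi_t=U(t)\chi(hD_y)\chi(y)U(t)^{-1}.
$$
This commutes with $hD_t-\Lambda$. By Egorov's theorem it is a pseudodifferential operator in $y$, microsupported near $(y,\eta)=0$ when $t$ is small. Let $B$ be a compactly supported microlocal cutoff over $X$ to $\{\tau>\frac12\}$ which is the identity near $(x_0,\xi_0)$, and take $A=\chi_tB$ for small $t$.

The semiclassical wave front set of $Be_\la$ lies in $\{\tau=(1-|\eta|^2_{g_t})^{1/2}\}$. On the part of this set above the microsupport of $\chi_t$, the operator $B$ is the identity, $\mathcal R$ is negligible and $hD_t+\Lambda'$ is elliptic. Hence $v=Ae_\la$ satisfies $(hD_t-\Lambda)v=O(h^\infty)$, and so $v(t)=U(t)v(0)+O(h^\infty)$ for small $t$. Let $f$ be the unitary semiclassical Fourier transform of $v(0)$. The WKB parametrix for $U(t)$ \cite[\S10.2]{Z} gives $v=Ef+O(h^\infty)$ near the origin.

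The operator $U(t)^{-1}$ is the adjoint of the propagator of $hD_t-\Lambda^*$, whose parametrix has the same phase. Thus, for every small $t'$ and with $x'=(y',t')$,
\begin{equation}\label{2.5}
f(\xi)=\la^{\frac d2}\int e^{-i\la\phi(x',\xi)}b(x',\xi)v(x')\,dy'+O(h^\infty),
\end{equation}
where $b$ is bounded in $C_0^\infty(X\times\Omega)$. The operator in \eqref{2.5} is bounded on $L^2(\R^d)$ by H\"ormander's theorem \cite[Theorem~2.1.1]{SBook}. Averaging in $t'$ gives the first part of \eqref{2.4}, and this implies the second part unless $r$ is small.

Now let $r$ be small, $x=(y,t)\in4Q_0$ and $|t'-t|\le r$. If $|y'-y|\ge Cr$ and $|z|\le r$, the $\xi$-gradient of $\phi(x,\xi)-\phi(x',\xi)-z\cdot\xi$ is comparable in size to $|x-x'|\ge\la^{-\frac12}$, and the higher $\xi$-derivatives are $O(|x-x'|)$. So such $y'$ contribute negligibly to $\cM_rf(x)$, and
$$
\cM_rf(x)\lesssim\int_{|y'-y|\le Cr}|v(y',t')|^2\,dy'+O(h^\infty).
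$$
We average over $|t'-t|\le r$. Since the kernel of $A$ is $O(\la^n(1+\la|x-x'|)^{-N})$ for all $N$, this proves \eqref{2.4}.
\end{proof}

We may assume that the side of $Q_0$ is a power of two. Eigenfunctions are microlocalized to $S^*M$, and compactly microlocalized operators are uniformly bounded on $L^p$. So, by a microlocal partition of unity, $\|e_\la\|_{L^p(M)}$ is controlled by finitely many norms $\|Ef\|_{L^p(Q_0)}$ and a negligible error. In view of \eqref{1.2} and \eqref{2.4}, Theorem~\ref{main} follows if we show that
\begin{equation}\label{2.6}
\int_{Q_0}|Ef|^p\le C_\delta\,\la\, m^{\frac2d}\|f\|_2^2+\negl
\end{equation}
whenever $\|f\|_2\le1$, $r\ge\la^{-\frac12+\delta}$, $m\ge\la^{-n}$ and $\cM_rf\le m$ on $4Q_0$.

Next we recall the wave packet decomposition of such an $f$ on a cube $Q\subset Q_0$ with center $x_Q$ and side $\ell\ge\la^{-\frac12}$. Put
$$
\theta=(\la\ell)^{-\frac12},\qquad w=\ell\theta=(\ell/\la)^{\frac12},\qquad\tw=\la^\e w,
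$$
where $\e>0$ will be very small. We write $a\lessapprox b$ if $a\le C_\e\la^{C\e}b+\negl$, with $C$ depending only on $n$.

Take a real $\psi\in C_0^\infty((-1,1)^d)$ with $\sum_{k\in\Z^d}\psi(\cdot-k)^2=1$. For $T=(\xi_T,v_T)\in(\theta\Z^d\cap\frac78\Omega)\times w\Z^d$, let
$$
\varphi_T(\xi)=(2\pi\theta)^{-\frac d2}\psi\bigl((\xi-\xi_T)/\theta\bigr)e^{-i\la(\phi(x_Q,\xi)+v_T\cdot\xi)},\qquad c_T=\langle f,\varphi_T\rangle,\qquad\om_T=|c_T|^2 .
$$
For a set $\WW$ of indices write $f_\WW=\sum_{\WW}c_T\varphi_T$, $u_\WW=Ef_\WW$ and $\om(\WW)=\sum_\WW\om_T$. Expanding in Fourier series shows that the $\varphi_T$ act as a Parseval frame:
\begin{equation}\label{2.7}
f=\sum_Tc_T\varphi_T,\qquad\sum_T\om_T=\|f\|_2^2,\qquad\|f_\WW\|_2^2\le\om(\WW).
\end{equation}

Let $z_T(x)=\Gamma(x,\xi_T)-\Gamma(x_Q,\xi_T)-v_T$. We identify $T$ with the tube $\{x\in4Q:|z_T(x)|\le\tw\}$, and define $2T$ by doubling $\tw$. Since $\la\ell\theta^2=1$, Taylor's formula gives
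\begin{equation}\label{2.8}
e^{i\la\phi(x,\xi)}\varphi_T(\xi)=\theta^{-\frac d2}e^{i\la z_T(x)\cdot\xi}\,\Psi_{T,x}\bigl((\xi-\xi_T)/\theta\bigr),\qquad x\in4Q,
\end{equation}
with $\Psi_{T,x}$ bounded in $C_0^\infty$. Hence $|u_T|^2\lesssim\om_Tw^{-d}(1+|z_T|/w)^{-N}$ for all $N$. In particular $u_T$ is negligible on $4Q\setminus T$, and for a cube $Q'\subset Q$ of side $D$,
\begin{equation}\label{2.9}
\int_{2Q'}|u_T|^p\lesssim\om_T^{p/2}w^{-2}D=\la\,(D/\ell)\,\om_T^{p/2}.
\end{equation}
Let $\TT$ be the set of tubes which meet $Q$ and have $c_T\ne0$. Then $\#\TT\le\la^C$, and $Ef-u_\TT$ is negligible on $Q$. From now on all tubes belong to $\TT$.

By \eqref{2.8}, the Fourier transform of $e^{i\la\phi(x,\cdot)}\varphi_T$ decays rapidly, at scale $\la w$, away from $\la z_T(x)$. So, for $s\ge\tw$ and up to negligible errors, this function is fixed by $\Pi_{2s}$ if $|z_T(x)|\le s$, and is annihilated by $\Pi_s$ if $|z_T(x)|>2s$. By Bessel's inequality and \eqref{2.7}, we get, for $x\in4Q$ and $\WW\subset\TT$,
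\begin{equation}\label{2.10}
\begin{gathered}
\sum_{|z_T(x)|\le s}\om_T\le2\cM_{2s}f(x)+\negl,\\
\cM_sf_\WW(x)\le2\sum_{|z_T(x)|\le2s}\om_T+\negl .
\end{gathered}
\end{equation}
Finally, \eqref{2.1} and \eqref{2.2} imply
\begin{gather}
|z_T(x)-z_{T'}(x)|\le|z_T(x')-z_{T'}(x')|+2|x-x'|\,|\xi_T-\xi_{T'}|,\label{2.11}\\
\operatorname{diam}(2T\cap2T')\lesssim\frac{\tw}{|\xi_T-\xi_{T'}|},\qquad|T\cap T'|\lesssim\frac{\tw^{\,d+1}}{|\xi_T-\xi_{T'}|}.\label{2.12}
\end{gather}

\section{Proof of the sharp localized $L^{p_c}$-bounds}

We shall need a form of refined decoupling in which the pieces may be groups of wave packets.

\begin{lemma}\label{dec}
Let $Q'\subset Q_0$ be a cube of side $D$, let $(\la D)^{-\frac12}\le\kappa\le1$, and let $W\ge(\la\kappa)^{-1}$. Consider a family of at most $\la^C$ functions $f_V$, with $\|f_V\|_2\le1$ and $f_V$ supported within $O(\kappa)$ of a point $\xi_V\in\Omega$. Let $z_V(x)$ differ from $\Gamma(x,\xi_V)$ by a constant, and let $\om_V>0$. Suppose that, for each $x\in2Q'$,
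\begin{enumerate}
\item[(a)] $Ef_V(x)$ is negligible if $|z_V(x)|>W$;
\item[(b)] each cube of side $\kappa$ contains $\xi_V$ for at most $\nu$ of the $V$ with $|z_V(x)|\le W$;
\item[(c)] $\sum_{|z_V(x)|\le2W}\om_V\le\mu$.
\end{enumerate}
Then, for every $\e>0$,
$$
\int_{Q'}\Bigl|\sum_VEf_V\Bigr|^p\lessapprox\nu^{\frac p2}\mu^{\frac2d}\sum_V\om_V^{-\frac2d}\int_{2Q'}|Ef_V|^p .
$$
\end{lemma}

We defer its proof to the end of the section, and first use it to obtain \eqref{2.6}.

Given $\delta$, we choose several small powers of $\la$, in the following order. Put $S=\la^{\delta/2}$. Take an integer $J$, and a power of two $K\approx\la^{1/J}$ with $K^J\ge\la$, such that $K^{6d}\le S^{1/4}$. Then put
$$
N_J=\la^{\e_1},\qquad N_{j-1}=N_j^{d+2}\quad(0\le j\le J),
$$
with $\e_1>0$ so small that $N_{-1}^5\le S^{1/4}$. We record that
\begin{equation}\label{3.1}
N_j^{p-1}N_{j-1}^{-2/d}=N_j^{-1}\quad\text{and}\quad\tfrac p2+2\le5 .
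\end{equation}
Let $L\approx N_J^{1/(12d^2)}$ be a power of two. Last, choose $\e$ so small compared with $\e_1$ that a factor $N_J^{-1/(2d)}$ absorbs the losses implicit in $\lessapprox$.

In the next proposition $\la^{-\frac12+\frac{2\delta}3}\le r\le1$, and $\rho$ is a power of two with $\rho\approx cr$, where $c>0$ is a sufficiently small constant. Thus
\begin{equation}\label{3.2}
w\le\la^{-\frac12}\le\rho/S .
\end{equation}

\begin{proposition}\label{step}
Let $Q$ be a dyadic subcube of $Q_0$ of side $\ell\ge\la^{-\frac12}$. Suppose that $\|f\|_2\le1$ and that $\cM_rf\le m$ on $4Q$, where $m\ge\la^{-n}$. If $\ell\le\rho$, then
\begin{equation}\label{3.3}
\int_Q|Ef|^p\lesssim\la m^{\frac2d}\|f\|_2^2+\negl .
\end{equation}
If $\ell>\rho$, divide $Q$ into cubes $Q'$ of side $\ell/L$. Then there are sets $\WW(Q')\subset\TT$ such that the functions $f_{Q'}=f_{\WW(Q')}$ satisfy
\begin{gather}
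\int_Q|Ef|^p\lesssim\la m^{\frac2d}\|f\|_2^2+\sum_{Q'}\int_{Q'}|Ef_{Q'}|^p+\negl,\label{3.4}\\
\sum_{Q'}\|f_{Q'}\|_2^2\lesssim\|f\|_2^2,\qquad\sup_{4Q}\cM_{r/4}f_{Q'}\lesssim m.\label{3.5}
\end{gather}
\end{proposition}

To deduce \eqref{2.6}, we start with $Q=Q_0$ and apply \eqref{3.4} repeatedly, until \eqref{3.3} is available. Since $L$ is a fixed power of $\la$, this takes $O_\delta(1)$ steps. Each step divides $r$ by $4$ and multiplies $m$ and the total mass by constants. It does not increase the individual $L^2$-norms, and it enlarges supports by $O(\la^{-\frac14})$. The sides never fall below $\rho/L\ge\la^{-\frac12}$. So the hypotheses persist, and \eqref{2.6} follows.

\begin{proof}[Proof of Proposition~\ref{step}]
We omit negligible errors. By \eqref{2.10},
\begin{equation}\label{3.6}
\sum_{|z_T(x)|\le r/2}\om_T\lesssim m,\qquad x\in4Q .
\end{equation}
If $\ell\le\rho$, every tube meeting $Q$ has $|z_T(x_Q)|\le r/2$. Then $\om(\TT)\lesssim m$, and \eqref{3.3} follows from \eqref{2.3} and \eqref{2.7}. So let $\ell>\rho$.

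\smallskip
\noindent\emph{Boxes.}
Let $Q'\subset Q$ be a cube of side $D\ge\rho$. We put two tubes in the same \emph{$Q'$-box} if their frequencies $\xi_T$ lie in the same dyadic cube of side $\rho/D$ and their positions $z_T(x_{Q'})$ lie in the same dyadic cube of side $\rho$. We shall use three facts.
\begin{enumerate}
\item[(B1)] If $T$ and $T'$ are in the same $Q'$-box, then $|z_T-z_{T'}|\le C_1\rho$ on $4Q'$.
\item[(B2)] A family of tubes meets $O(1)$ $Q'$-boxes if its frequencies have diameter $O(\rho/D)$ and, for some $x\in4Q'$, the points $z_T(x)$ have diameter $O(\rho)$.
\item[(B3)] For $x\in4Q'$, the $Q'$-boxes $V$ which contain a tube with $|z_T(x)|\le4C_1\rho$ satisfy $\sum\om(V)\lesssim m$.
\end{enumerate}
The first two follow from \eqref{2.11}, with $C_1\ge1$ depending only on $d$. The third follows from (B1) and \eqref{3.6}, as $5C_1\rho\le r/2$. In particular, $\om(V)\lesssim m$ for every $Q$-box $V$.

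Let $T$ be a tube and $V$ its $Q$-box. We call $T$ \emph{large} if $\om_T\ge m/N_{-1}$, \emph{dominant} if it is not large and $\om_T\ge\om(V)/N_J$, and \emph{diffuse} otherwise. We estimate the three classes separately.

\smallskip
\noindent\emph{Large tubes.}
Let $\LL$ be the set of these. Then $\#\LL\le N_{-1}\|f\|_2^2/m$. By \eqref{3.6}, for each $x$ only $O(N_{-1})$ of them have $|z_T(x)|\le r/2$.

Let $Y$ be the set of points of $Q$ lying on two large tubes with $|\xi_T-\xi_{T'}|\ge\rho/\ell$. The large tubes through a point of $Q\setminus Y$ belong to $O(1)$ $Q$-boxes, by (B2). Therefore \eqref{2.3} gives
$$
\int_{Q\setminus Y}|u_\LL|^p\lesssim\sum_V\int_Q|u_{\LL\cap V}|^p\lesssim\la\sum_V\om(V)^{\frac p2}\lesssim\la m^{\frac2d}\|f\|_2^2 .
$$

To bound $|Y|$, fix $T\in\LL$ and a dyadic $s\in[\rho/\ell,1]$. Cut $T\cap Q$ into $O(\ell s/\rho)$ pieces of diameter $O(\rho/s)$, and mark a point $x$ in each. If $T'$ meets a piece and $|\xi_T-\xi_{T'}|\le2s$, then $|z_{T'}(x)|\le C\rho\le r/2$ by \eqref{2.11}. Hence $T\cap Q$ meets $O(N_{-1}\ell s/\rho)$ large tubes with $s\le|\xi_T-\xi_{T'}|\le2s$. By \eqref{2.12}, each intersection has measure $O(\tw^{\,d+1}/s)$. Summing over $s$ and $T$ yields
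$$
|Y|\lessapprox N_{-1}^2\,m^{-1}\|f\|_2^2\;\ell\,w^{d+1}/\rho .
$$
Also $|u_\LL|^2\lesssim N_{-1}mw^{-d}$, by the Cauchy--Schwarz inequality and \eqref{3.6}. Since $dp/2=d+2$ and $\ell=\la w^2$, we obtain
$$
\int_Y|u_\LL|^p\lessapprox N_{-1}^5\,\frac w\rho\,\la m^{\frac2d}\|f\|_2^2\le S^{-\frac12}\la m^{\frac2d}\|f\|_2^2 .
$$
So the large tubes contribute $O(\la m^{2/d}\|f\|_2^2)$.

\smallskip
\noindent\emph{Dominant tubes.}
Put $D_j=\min(\ell,K^j\rho)$, so that $D_0=\rho$ and $D_J=\ell$. We claim that, for $0\le j\le J$,
\begin{equation}\label{3.7}
\int_{Q'}|u_\WW|^p\lesssim\la\,(D_j/\ell)\,m^{\frac2d}\,\om(\WW)
\end{equation}
whenever $Q'$ is a dyadic subcube of $Q$ of side $D_j$ and $\WW\subset\TT\setminus\LL$ has at most $N_j$ tubes in each $Q'$-box. A $Q$-box has at most $N_J$ dominant tubes, so the case $j=J$ gives the bound that we need.

We use induction on $j$. If $j=0$, each point of $Q'$ lies on $O(N_0)$ tubes of $\WW$, by (B2). Thus $|u_\WW|^p\lesssim N_0^{p-1}\sum_\WW|u_T|^p$ there. As $\om_T<m/N_{-1}$, \eqref{3.7} follows from \eqref{2.9} and \eqref{3.1}.

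Let $j\ge1$, and divide $Q'$ into cubes $Q''$ of side $D=D_{j-1}$. Let $\WW''$ consist of the tubes of $\WW$ which meet $Q''$. A tube meets $O(D_j/D)$ of these cubes, so it suffices to prove that
\begin{equation}\label{3.8}
\int_{Q''}|u_{\WW''}|^p\lesssim\la\,(D/\ell)\,m^{\frac2d}\,\om(\WW'').
\end{equation}
Let $V$ range over the nonempty intersections of $\WW''$ with the $Q''$-boxes, and put
$$
V^\flat=\{T\in V:\ \om_T<\om(V)/N_{j-1}\}.
$$
Each $V\setminus V^\flat$ has at most $N_{j-1}$ tubes, so the induction hypothesis applies to the union of these sets. It remains to treat $\sum_Vu_{V^\flat}$.

By (B2) for $Q'$, a subset of $V$ whose frequencies have diameter $O(\rho/D_j)$ has $O(N_j)$ elements. In particular $\#V\lesssim K^dN_j$. Let $Y_V$ be the set of points lying on two tubes of $V$ with $|\xi_T-\xi_{T'}|\ge\rho/D_j$. Any other point lies on $O(N_j)$ tubes of $V$. So \eqref{2.9} and \eqref{3.1} give
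$$
\int_{2Q''\setminus Y_V}|u_{V^\flat}|^p\lesssim N_j^{p-1}\la\,(D/\ell)\sum_{T\in V^\flat}\om_T^{\frac p2}\le N_j^{-1}\la\,(D/\ell)\,\om(V)^{\frac p2}.
$$
Moreover, $|u_{V^\flat}|^2\lesssim K^dN_j\,\om(V)w^{-d}$, while \eqref{2.12} gives $|Y_V|\lessapprox(K^dN_j)^2w^{d+1}KD/\rho$. Hence
$$
\int_{Y_V}|u_{V^\flat}|^p\lessapprox K^{6d}N_j^5\,\frac w\rho\,\la\,(D/\ell)\,\om(V)^{\frac p2}\le N_j^{-1}\la\,(D/\ell)\,\om(V)^{\frac p2}.
$$

Now apply Lemma~\ref{dec} on $Q''$ to the functions $f_{V^\flat}$. We take $\kappa=\rho/D$, $W=2C_1\rho$ and $\om_V=\om(V)$, and let $\xi_V,z_V$ be those of any one tube of $V$. The conditions on $\kappa$, $W$ and the supports hold by \eqref{3.2}. By (B1), (B2) and (B3), respectively, we have (a), (b) and (c), with $\nu=O(1)$ and $\mu=O(m)$. We conclude that
$$
\int_{Q''}\Bigl|\sum_Vu_{V^\flat}\Bigr|^p\lessapprox N_j^{-1}\la\,(D/\ell)\,m^{\frac2d}\,\om(\WW'').
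$$
The factor $N_j^{-1}$ absorbs the loss, which proves \eqref{3.8} and the claim.

\smallskip
\noindent\emph{Diffuse tubes.}
Put $\gamma=N_J^{-1/2}$, and consider the diffuse tubes of a $Q$-box $V$. Suppose that, for some $x\in2Q$, those with $x\in2T$ have total weight at least $\gamma\,\om(V)$. We then remove them, and call them a bush with center $x$. We repeat this with the remaining tubes for as long as possible. This produces at most $\gamma^{-1}$ disjoint bushes in $V$.

For a cube $Q'$ of side $\ell/L$ as in the statement, let $\WW(Q')$ be the union of the bushes, from all boxes, whose centers lie in $3Q'$. A tube belongs to $O(1)$ of these sets. So \eqref{3.5} follows from \eqref{2.7}, \eqref{2.10} and \eqref{3.6}.

Let $\WW^*(Q')$ be the set of all other diffuse tubes, and fix $x\in2Q'$. Consider a bush with center outside $3Q'$. By \eqref{2.12}, the frequencies of its tubes with $x\in2T$ have diameter $O(\tw L/\ell)=O(\la^\e L\theta)$. Each frequency occurs $O(\la^{d\e})$ times, so there are $\lessapprox L^d$ such tubes. The tubes of $\WW^*(Q')\cap V$ with $x\in2T$ therefore have total weight
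$$
\lessapprox\bigl(\gamma+\gamma^{-1}L^dN_J^{-1}\bigr)\om(V)\lesssim L^d\gamma\,\om(V).
$$
Here the first term accounts for the tubes lying in no bush. Summing over $V$ by (B3), we find that
$$
\sum_{T\in\WW^*(Q'),\ x\in2T}\om_T\lessapprox L^d\gamma\, m .
$$

We apply Lemma~\ref{dec} on $Q'$ to the individual wave packets of $\WW^*(Q')$, with $\kappa=L^{\frac12}\theta$, $W=\tw$, $\nu\lessapprox L^{\frac d2}$ and $\mu\lessapprox L^d\gamma m$. Using \eqref{2.9} and adding over the $L^{d+1}$ cubes, we get
$$
\sum_{Q'}\int_{Q'}|u_{\WW^*(Q')}|^p\lessapprox L^{\frac{3d}2+3}N_J^{-\frac1d}\la m^{\frac2d}\|f\|_2^2\lesssim N_J^{-\frac1{2d}}\la m^{\frac2d}\|f\|_2^2 .
$$
Once more the gain absorbs the loss. Together with the bounds for the large and dominant tubes, this proves \eqref{3.4}.
\end{proof}

\begin{proof}[End of Proof of Theorem~\ref{main}]
It remains to prove Lemma~\ref{dec}. The theorem of Bourgain and Demeter \cite[Theorem~1.1]{BD} gives
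\begin{equation}\label{3.9}
\Bigl\|\sum F_i\Bigr\|_{L^p(\R^n)}^p\le C_\e R^\e\Bigl(\sum\|F_i\|_{L^p(\R^n)}^2\Bigr)^{\frac p2}
\end{equation}
if the $\widehat F_i$ are supported in the $R^{-2}$-neighborhoods of caps of diameter $O(R^{-1})$, with $R^{-1}$-separated centers, on a bounded piece of an elliptic paraboloid.

By homogeneity we may assume that $\mu=1$. Let $n_0\le\la^C$ be the number of indices $V$, and let $R\approx\la^\e$ be a power of two. Put $s_i=R^{-3-i}$, and let $I\ge0$ be the least integer with $s_I<R^4\kappa$. Then $R^I\le\la$ and $I=O(1/\e)$. For $0\le i\le I$ and each dyadic cube $\tau$ of side $s_i$ containing some $\xi_V$, put
$$
u_\tau=\sum_{\xi_V\in\tau}Ef_V,\qquad
G_\tau=\sum_{\xi_V\in\tau}\Bigl(\om_V\mathbf 1\bigl\{|z_V|\le(2-\tfrac i{I+1})W\bigr\}+n_0^{-1}\Bigr),
$$
and let
$$
\Phi_i=\sum_\tau\int_{Q_i'}|u_\tau|^p\,G_\tau^{-\frac2d},\qquad Q_i'=(1+\tfrac i{I+1})Q'.
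$$
Since $G_\tau\ge\la^{-C}$, the weights do not affect negligible errors.

When $i=0$ there are $O(R^{3d})$ cubes, and $G_\tau\le2$ by (c). Hence $\int_{Q'}|\sum Ef_V|^p\lessapprox\Phi_0$. When $i=I$, (a), (b) and H\"older's inequality give
$$
|u_\tau|^p\lessapprox\nu^{\frac p2}\Bigl(\sum_{\xi_V\in\tau,\ |z_V|\le W}|Ef_V|^2\Bigr)^{\frac p2}\le\nu^{\frac p2}G_\tau^{\frac2d}\sum_{\xi_V\in\tau}\om_V^{-\frac2d}|Ef_V|^p .
$$
So the lemma follows once we show that
\begin{equation}\label{3.10}
\Phi_i\le C_\e R^\e\Phi_{i+1}+\negl,\qquad i<I .
\end{equation}

Fix $\tau$ of side $s=s_i\ge R^4\kappa$ and a point $\xi_\tau\in\tau\cap\Omega$. Let $\tau'$ denote its subcubes of side $s/R$. In the coordinates $(z,t)=(\Gamma(x,\xi_\tau),t)$, tile space by cells $U$ of side $R^3/(\la s)$ in $z$ and $R^3/(\la s^2)$ in $t$. Their diameter is $O(R^{-5}D)$, so $2U\subset Q'_{i+1}$ if $U$ meets $Q_i'$. Fix such a cell. If $\xi_V\in\tau$, then \eqref{2.1} shows that $z_V$ varies on $2U$ by $O(R^3/(\la s))=O(W/R)$. Consequently
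\begin{equation}\label{3.11}
\sum_{\tau'}g_{\tau'}\le\inf_UG_\tau,\qquad\text{where }g_{\tau'}=\sup_{2U}G_{\tau'} .
\end{equation}

For bounded $\eta$, Taylor's formula gives
$$
\phi(x,\xi_\tau+s\eta)-\phi(x,\xi_\tau)=s\,z\cdot\eta+\tfrac{s^2}2\langle\partial_\xi^2\phi(x,\xi_\tau)\eta,\eta\rangle+O(s^3),
$$
and the error has the same bound after differentiation in $(z,t)$. Let $(z_U,t_U)$ be the center of $U$, and put $Z=(\la s(z-z_U),\la s^2(t-t_U))$. In these variables $U$ is a cube of side $R^3$, and $\la$ times the above expression equals
$$
c(\eta)+Z\cdot\bigl(\eta,\tfrac12\langle H\eta,\eta\rangle\bigr)+\mathcal E(Z,\eta).
$$
Here $H$, the $t$-derivative of $\partial^2_\xi\phi(x(z,t),\xi_\tau)$ at the center, is close to minus the identity. Moreover $|\partial_Z^\alpha\mathcal E|\lesssim R^{-3|\alpha|}$ on $2U$ for $\alpha\ne0$. Indeed, the first derivatives are $O(s+\operatorname{diam}U)$, the higher ones are $O((\la s^2)^{1-|\alpha|})$, and we have $s\le R^{-3}$ and $\la s^2\ge R^8$.

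Let $\chi_U$ be a standard cutoff which equals $1$ on $U$ and is supported in $2U$. We integrate by parts in $Z$ for each fixed $\eta$. This shows that the Fourier transform in $Z$ of $\chi_Ue^{-i\la\phi(x,\xi_\tau)}u_{\tau'}$ decays rapidly, at scale $R^{-3}$, away from the $O(R^{-1})$-cap of $\{(\eta,\frac12\langle H\eta,\eta\rangle)\}$ corresponding to $\tau'$. The part outside the $R^{-2}$-neighborhood of this cap is negligible. So \eqref{3.9} and H\"older's inequality give, up to negligible errors,
$$
\int_U|u_\tau|^p\lesssim R^\e\Bigl(\sum_{\tau'}\|u_{\tau'}\|^2_{L^p(2U)}\Bigr)^{\frac p2}
\le R^\e\Bigl(\sum_{\tau'}g_{\tau'}\Bigr)^{\frac2d}\sum_{\tau'}g_{\tau'}^{-\frac2d}\int_{2U}|u_{\tau'}|^p .
$$
By \eqref{3.11}, it follows that
$$
\int_U|u_\tau|^pG_\tau^{-\frac2d}\lesssim R^\e\sum_{\tau'}\int_{2U}|u_{\tau'}|^pG_{\tau'}^{-\frac2d}+\negl .
$$
Summing over $U$ and $\tau$ yields \eqref{3.10}.
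\end{proof}

\section{Localized estimates for other exponents and smaller radii}

The inequality \eqref{1.6} is trivial for $p=2$, and it is \eqref{1.3} for $p=p_c$. For $p=\infty$ it is the bound $\|e_\la\|_{L^\infty}\le C\la^{\frac{n-1}2}\cN_r(e_\la)$ of \cite[(3.3)]{Sloc}. Between these values both exponents in \eqref{1.6} are affine in $1/p$, so H\"older's inequality gives the remaining cases.

\begin{proof}[Proof of Theorem~\ref{small}]
Let $p=p_c$, and suppose first that $r\ge\la^{-\frac12}$. Decompose the function $f$ of Lemma~\ref{rep} into wave packets on $Q_0$, and apply Lemma~\ref{dec} to them with $\kappa=\theta$, $W=\tw$ and $\nu\lessapprox1$. Put $r'=\max(r,4\la^{\e-\frac12})$. By \eqref{2.10}, \eqref{2.4} and a covering argument, we can take $\mu\lesssim\cN_{r'}(e_\la)^2\lessapprox\cN_r(e_\la)^2$. Then \eqref{2.9} gives
$$
\int_{Q_0}|Ef|^p\lessapprox\la\,\cN_r(e_\la)^{\frac4d}\|f\|_2^2,
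$$
which proves \eqref{1.7} for these $r$.

This argument is local. If we take $r=\la^{-\frac12}$ and use finitely many covectors over a point $x_0$, it shows that, for some constants $0<c<c'$ and every $\e>0$,
\begin{equation}\label{4.1}
\int_{B_c(x_0)}|e_\la|^p\le C_\e\la^\e\Bigl(\sup_x\frac1{|B_r(x)|}\int_{B_r(x)}|e_\la|^2\Bigr)^{\frac2d}\int_{B_{c'}(x_0)}|e_\la|^2 .
\end{equation}
The negligible errors have been absorbed, since they are relative to $\|e_\la\|_{L^2(B_{c'}(x_0))}$, whose square is controlled by the supremum. For bounded $\la\ge1$, \eqref{4.1} is a consequence of interior elliptic regularity. It is homogeneous in $e_\la$, and its constants depend only on a lower bound for the injectivity radius and on bounds for the derivatives of the metric in normal coordinates. So it holds uniformly for the metrics $\ell^{-2}g$ with $0<\ell\le1$.

Given $\la^{-1}\le r<\la^{-\frac12}$, take $\ell=\la r^2$. In the metric $\ell^{-2}g$ the frequency of $e_\la$ is $\la'=(\la r)^2\ge1$, and the balls $B_r(x)$ have radius $r/\ell=(\la')^{-\frac12}$. In terms of $g$, therefore, \eqref{4.1} gives
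$$
\int_{B_{c\ell}(x_0)}|e_\la|^p\le C_\e(\la r)^{2\e}\,r^{-2}\,\cN_r(e_\la)^{\frac4d}\int_{B_{c'\ell}(x_0)}|e_\la|^2 .
$$
Summing over a boundedly overlapping cover of $M$ proves \eqref{1.7}.
\end{proof}

\section{Remarks on spherical harmonics}

We finish with the examples. First, the power $1-\frac2p$ in \eqref{1.6} cannot be raised for any $2<p<\infty$. To see this, fix $N$ great circles, no three of which have a common point, and let $F$ be the sum of normalized highest weight harmonics about them. As $\la\to\infty$ the summands concentrate on essentially disjoint sets, so that $\|F\|_2^2\approx N$ and $\|F\|_p^p\approx N\la^{p\sigma(p)}$ for $p\le p_c$. Also $\cN_r(F)=O(1)$, uniformly in $N$, once $r$ is small and $\la$ is large. This settles $p\le p_c$. For $p\ge p_c$ we have the more precise statement in Theorem~\ref{sharp}(i).

\begin{proof}[Proof of Theorem~\ref{sharp}(i)]
Let $\pi_k$ be the projection onto the real spherical harmonics of degree $k$, and let $d_k\approx\la^d$ be its rank. Let $Z_x$ be the normalized zonal function with pole $x$. It is classical that $Z_x(x)\approx\la^{d/2}$ and $|Z_x(y)|\lesssim\operatorname{dist}(y,\pm x)^{-d/2}$. If $x$ is uniformly distributed, the reproducing property gives
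\begin{equation}\label{5.1}
\EE\langle Z_x,h\rangle^2=d_k^{-1}\|\pi_kh\|_2^2,\qquad\EE\, Z_x(y)^2=|S^n|^{-1}.
\end{equation}
If $r$ is bounded below, a single zonal function is the required example. So let $r$ be small. Put $N=\lfloor\mu^{-2}\rfloor\le r^{-d}\le\la^{d/2}$, and let
$$
F=\sum_{j=1}^N\pm Z_{x_j},
$$
with independent uniform points and signs. We show that the bounds we need hold with probability tending to one as $r\to0$.

By \eqref{5.1}, $\|F\|_2^2$ has mean $N$ and variance $O(N^2\la^{-d})$, so $\|F\|_2^2\approx N$ with high probability. The contribution to $F(x_j)$ of the terms other than the $j$-th has second moment $O(N)=o(\la^d)$. So, with high probability, $|F(x_j)|\gtrsim\la^{d/2}$ for at least half of the $j$. As $N^2\la^{-n}\to0$, the balls $B_{1/\la}(x_j)$ are disjoint with high probability. Interior elliptic estimates on these balls then give
$$
\|F\|_p\gtrsim N^{\frac1p}\la^{\frac d2-\frac np}=N^{\frac1p}\la^{\sigma(p)},\qquad p\ge p_c .
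$$
It remains to show that $\cN_r(F)=O(1)$, for then $e_\la=F/\|F\|_2$ has the stated properties.

Cover $S^n$ by $O(r^{-n})$ balls $B$ of radius $r$. Say that $j$ is near $B$ if $\operatorname{dist}(B,\pm x_j)\le r^{1-\frac1{2n}}$. The probability that at least $2n+2$ indices are near $B$ is $O((Nr^{n-\frac12})^{2n+2})=O(r^{n+1})$. So, with high probability, every $B$ has $O(1)$ near indices. By \eqref{1.2}, these contribute $O(1)$ to $r^{-\frac12}\|F\|_{L^2(B)}$.

Let $X_j\in L^2(B)$ be the restriction of $\pm r^{-\frac12}Z_{x_j}$ if $j$ is not near $B$, and $0$ otherwise. These vectors are independent, symmetric and identically distributed. The pointwise bound for $Z_x$, \eqref{5.1} and the dual of the upper bound in \eqref{1.2} give
$$
\|X_j\|\le b=Cr^{\frac d{4n}},\qquad\sum_j\EE\|X_j\|^2\lesssim Nr^d\le1,
$$
$$
s^2=\sup_{\|h\|=1}\sum_j\EE\langle X_j,h\rangle^2\lesssim N\la^{-d}\le r^d .
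$$
Talagrand's concentration inequality (see \cite[Theorem~12.5]{BLM}) implies that
$$
\Bigl\|\sum X_j\Bigr\|\le C\Bigl(\EE\Bigl\|\sum X_j\Bigr\|+s\sqrt u+bu\Bigr)
$$
outside an event of probability $e^{-u}$. With $u=r^{-\frac d{4n}}$ the right side is $O(1)$, and a union bound over the balls completes the proof.
\end{proof}

For the second part we transplant to the sphere Bourgain's example \cite{B93} of a logarithmic loss in the periodic Strichartz estimate. The link is that, near the equator, spherical harmonics are modeled by solutions of the harmonic oscillator.

\begin{proof}[Proof of Theorem~\ref{sharp}(ii)]
Let $p=p_c$ and $N=\lfloor k^{1/(40d)}\rfloor$. For $Y\in\R^d$ put
$$
u_0(Y)=\prod_{i=1}^dv_0(Y_i),\qquad v_0(\zeta)=N^{-\frac12}e^{-\zeta^2/2N^2}\sum_{j=1}^Ne^{ij\zeta},
$$
and let $u(\cdot,t)=e^{-it\mathcal H}u_0$, where $\mathcal H=\frac12(-\Delta+|Y|^2-d)$. We claim that
\begin{equation}\label{5.2}
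\begin{gathered}
\|u(\cdot,t)\|_2^2\lesssim N^d,\qquad\sup_{Y_0,\,t}\int_{|Y-Y_0|\le1}|u(Y,t)|^2\,dY\lesssim1,\\
\int_{-\pi}^{\pi}\int|u|^p\,dYdt\gtrsim N^d\log N .
\end{gathered}
\end{equation}

For $\alpha\in\C^d$ let $g_\alpha(Y)=\exp(-\frac12|Y|^2+2\alpha\cdot Y-\alpha\cdot\alpha-|\alpha|^2)$. If $2\alpha=Y_0+i\eta$, this is a unimodular multiple of $e^{i\eta\cdot Y-|Y-Y_0|^2/2}$. These coherent states satisfy $e^{-it\mathcal H}g_\alpha=g_{e^{-it}\alpha}$, and $u_0=c_d\int\langle u_0,g_\alpha\rangle g_\alpha\,d\alpha$. Evaluating the Gaussian integrals gives
\begin{equation}\label{5.3}
|\langle u_0,g_\alpha\rangle|\lesssim N^{-\frac d2}e^{-c|\alpha|^2/N^2}.
\end{equation}
The right side is invariant under $\alpha\mapsto e^{it}\alpha$, so the same bound holds for $u(\cdot,t)$. Squaring and using Plancherel's theorem in $\eta$, we get
$$
\int|u(Y,t)|^2e^{-|Y-Y_0|^2}\,dY\lesssim e^{-c'|Y_0|^2/N^2}.
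$$
This implies the first two bounds in \eqref{5.2}.

By the lens transform, $|u(Y,t)|=(\cos t)^{-\frac d2}\prod_i|v(Y_i/\cos t,\tan t)|$ for $|t|<\frac\pi2$, where $v(\cdot,s)=e^{is\partial_\zeta^2/2}v_0$. The last integral in \eqref{5.2} is therefore at least $\int(\int|v|^p\,d\zeta)^d\,ds$. Explicitly,
$$
v(\zeta,s)=N^{-\frac12}\sum_{j=1}^Ne^{i(j\zeta-j^2s/2)}\,(1+is/N^2)^{-\frac12}\exp\Bigl(-\frac{(\zeta-js)^2}{2(N^2+is)}\Bigr).
$$
Let $q\le N^{\frac12}$ be odd, let $1\le a\le q$ be prime to $q$, and let $l\in\Z$. Suppose that
$$
|s-4\pi a/q|\le\tfrac12N^{-2},\qquad|\zeta-2\pi l/q|\le\tfrac12N^{-1},\qquad|\zeta|\le N .
$$
Then the $j$-th term of the sum is $e^{2\pi i(lj-aj^2)/q}w_j$, where $\operatorname{Re}w_j\ge c$, $|w_j|\le C$ and $\sum|w_{j+1}-w_j|\le C$. The complete Gauss sum modulo $q$ has modulus $q^{\frac12}$. So summation by parts gives
$$
|v(\zeta,s)|\ge N^{-\frac12}\bigl(cNq^{-\frac12}-Cq\bigr)\gtrsim(N/q)^{\frac12}.
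$$
For each such $s$ the admissible $\zeta$ have measure $\gtrsim q$, whence $(\int|v|^p\,d\zeta)^d\gtrsim N^d(N/q)^2$. The intervals in $s$ are disjoint and have length $N^{-2}$. The sum of $q^{-2}$ over the pairs $(a,q)$ is $\gtrsim\log N$. This proves \eqref{5.2}.

Now write the points of $S^n\subset\C\times\R^d$ as $(z,y)$, with $z=e^{it}(1-|y|^2)^{\frac12}$ and $y=k^{-\frac12}Y$. The volume element is $k^{-\frac d2}dYdt$. The polynomial
$$
P_\alpha=e^{-|\alpha|^2}\bigl(z+2k^{-\frac12}\alpha\cdot y-k^{-1}(\alpha\cdot\alpha)\bar z\bigr)^k
$$
is harmonic, since the linear form is isotropic. Let $|\alpha|\le k^{\frac1{20}}$. If $|Y|\le k^{\frac1{10}}$, expanding the logarithm gives
$$
P_\alpha=e^{ikt}g_{e^{-it}\alpha}(Y)\bigl(1+O(k^{-\frac35})\bigr).
$$
If $|Y|>k^{\frac1{10}}$, both $|P_\alpha|$ and $|g_{e^{-it}\alpha}|$ are at most $e^{-|Y|^2/4}$. Consider the spherical harmonic
$$
F=c_d\int_{|\alpha|\le k^{1/20}}\langle u_0,g_\alpha\rangle P_\alpha\,d\alpha .
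$$
By these bounds and \eqref{5.3}, $F-e^{ikt}u$ tends to zero in $L^2(dY)$ and in $L^p(dY)$, uniformly in $t$, if we extend $F$ by zero to $|Y|>k^{\frac12}$. Also, $F$ is exponentially small where $|y|\ge\frac12$.

A ball of radius $r=\la^{-\frac12}$ which meets $\{|y|\le\frac12\}$ lies in a set of the form $|Y-Y_0|\le C$, $|t-t_0|\le Ck^{-\frac12}$. So \eqref{5.2} gives
$$
\|F\|_2^2\lesssim k^{-\frac d2}N^d,\qquad\cN_r(F)^2\lesssim\la^{-\frac d2},\qquad\|F\|_p^p\gtrsim k^{-\frac d2}N^d\log N .
$$
Hence $\|F\|_p^p\gtrsim\la\log\la\;\cN_r(F)^{\frac4d}\|F\|_2^2$, and we take $e_\la=F/\|F\|_2$.
\end{proof}

The best constant in \eqref{1.3} at $r=\la^{-\frac12}$ on the sphere thus lies between $c(\log\la)^{1/p_c}$ and $C_\e\la^\e$. We have not determined its exact order, nor how slowly $r\la^{\frac12}$ may tend to infinity without \eqref{1.3} breaking down.

\end{document}
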